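\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathrm E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title[Mutual hard walls]{Gaussian Surfaces Subject to Mutual Hard Walls:\\ Rigidity, Pressure and Scaling Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a stack of two-dimensional lattice Gaussian surfaces, either free fields or membranes, whose only interaction is that they may not cross. We show that at every mean spacing $\ell$ the stack has an infinite volume limit, which rescales to a three-dimensional Gaussian field. The stiffness of this field across the stack is produced by entropic repulsion alone and equals $-P'(\ell)$, where $P$ is the pressure. Free fields thus become rigid and converge jointly to the three-dimensional Gaussian free field. Membranes form a smectic, with the logarithmic fluctuations predicted by Landau, Peierls and Caill\'e. At large spacing, the pressure is of order $\ell^{-3/4}e^{-\sqrt\pi\ell}$ for free fields, and obeys Helfrich's law $P\sim c\,\ell^{-3}$ for membranes.
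\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Results}
\subsection{Setup, motivation and previous results}
Fix $s\in\{1,2\}$. A \emph{Gaussian surface} is a random real function $\psi$ on a two-dimensional lattice with energy $\frac12\sum_x|\nabla^s\psi(x)|^2$, where $\nabla$ is the forward discrete gradient and $\nabla^2$ is the discrete Hessian. For $s=1$ this is the discrete Gaussian free field (DGFF), and for $s=2$ it is the membrane model. Both are rough: in a domain of size $N$ the height has variance of order $\log N$ and $N^2$ respectively.

We place many such surfaces on top of each other and let each be a hard wall for its two neighbors. Sites are written $y=(x,k)$, with $x$ a horizontal position and $k$ the label of a surface. The operators $\nabla$ and $A:=(-\Delta)^s$ act on $x$, and $\nabla_z$ is the forward difference in $k$. Given a mean spacing $\ell>0$, the \emph{heights} $\varphi$ and the \emph{gaps} $g$ are expressed through a displacement field $h$ as
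\[
\varphi(x,k):=k\ell+h(x,k),\qquad g:=\nabla_z\varphi=\ell+\nabla_zh .
\]
On the torus $\Lambda_L:=(\Z/L\Z)^3$, with $L$ even, the law of the stack is
\begin{equation}
\mu_L(dh):=\frac1{Z_L(\ell)}\,e^{-H(h)}\,1_{\{g\ge0\}}\,dh,\qquad H(h):=\frac12\sum_{y}|\nabla^sh(y)|^2,
\end{equation}
where $dh$ is Lebesgue measure on $\{\sum_yh(y)=0\}$. The \emph{pressure} and the \emph{compression modulus} are
\[
P_L(\ell):=L^{-3}\,\frac{d}{d\ell}\log Z_L(\ell),\qquad B_L(\ell):=-P_L'(\ell).
\]

The repulsion of one DGFF from a fixed wall was determined to leading order by Bolthausen, Deuschel and Giacomin~\cite{BDG}, and the second order of its cost by Fels, Louidor and Wu~\cite{FLW}. On the binary tree, Fels, Hartung and Louidor~\cite{FHL1,FHL2} gave a sharp description of the conditional law. They found that the wall creates an effective localizing force, and that it splits the field into nearly independent pieces, on each of which the constraint costs only a constant. Their work is our starting point. We ask what this force does in the plane, when the wall is itself a random surface.

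This question has a long history in physics. Helfrich~\cite{He} argued in 1978 that collisions between membranes generate a pressure proportional to $\ell^{-3}$, and that they turn the stack into a smectic liquid crystal with modulus $-P'(\ell)$. A smectic should in turn have logarithmic height fluctuations, by the theory of Landau, Peierls and Caill\'e~\cite{Ca}. This picture is supported by X-ray experiments~\cite{Saf}. For $s=1$ the stack is the standard model of an array of domain walls, and its pressure is predicted to be exponentially small in $\ell$~\cite{FF}.

Rigorous work has mostly concerned substitutes for the stack. Bricmont, El Mellouki and Fr\"ohlich~\cite{BEF} replaced the neighbors of a surface by two rigid walls; see also~\cite{Sa} and, on the tree,~\cite{Wi}. A fixed number of ordered interfaces in high dimensions is treated in~\cite{BG}. Recently Adhikari, Gheissari and Peled~\cite{AGP} proved rigidity for infinitely many non-crossing \emph{integer-valued} surfaces at low temperature, where each surface is rigid to begin with.

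For $s=1$ the stack is also a convex gradient model on $\Z^3$. The classical scaling limits for such models~\cite{NS,GOS}, like their membrane analog~\cite{Th}, require uniform convexity. Fluctuation bounds for degenerate even potentials appear in~\cite{MP,Da}, and a scaling limit with a hard constraint was recently obtained for planar Lipschitz functions on the triangular lattice~\cite{OAI}. Here the vertical potential is not even and has no convexity away from the wall. For $s=2$ there is, in addition, no FKG inequality and no random walk representation. To our knowledge the results below are new for both values of $s$.

\subsection{Results: local statistics}
Write $(f,h):=\sum_yf(y)h(y)$, and let $\hat f(p,q)$ be the Fourier transform, with $p$ dual to $x$ and $q$ dual to $k$.

\begin{theorem}\label{t:1}
For every $\ell>0$, the law of $(h(y)-h(0))_y$ under $\mu_L$ converges locally as $L\to\infty$ to a law $\mu$, which is translation invariant and ergodic. There is $C=C(\ell)<\infty$ such that for all finitely supported $f:\Z^3\to\R$ with zero sum,
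\begin{equation}\label{e:IR}
\Var_\mu(f,h)\le C\int_{[-\pi,\pi]^3}\frac{|\hat f(p,q)|^2}{|p|^{2s}+q^2}\,dp\,dq .
\end{equation}
In particular, $\sup_y\Var_\mu(h(y)-h(0))<\infty$ if $s=1$.
\end{theorem}

Thus infinitely many non-crossing planar DGFFs are rigid, however far apart they are. The next theorem gives the strength of their repulsion.

\begin{theorem}\label{t:2}
The functions $P_L$ converge locally uniformly on $(0,\infty)$ to a limit $P$. There is $c_H\in(0,\infty)$ such that, as $\ell\to\infty$,
\[
P(\ell)\asymp\ell^{-3/4}e^{-\sqrt\pi\,\ell}\quad\text{if }s=1,\qquad\quad
P(\ell)=(2c_H+o(1))\,\ell^{-3}\quad\text{if }s=2 .
\]
\end{theorem}

For $s=1$ this says that $\ell$ is, up to $O(1)$, the typical maximum of the difference of two DGFFs in a box of area $1/P$. The factor $\ell^{-3/4}$ comes from the iterated logarithm in that maximum. This is a planar counterpart of the identification of the repulsion height in~\cite{FHL1,FHL2}.

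\subsection{Results: global statistics}
For $N\ge1$ and $(x,z)\in\R^2\times\R$, set
\[
h_N(x,z):=N^{(2-s)/2}\,h\big(\lfloor Nx\rfloor,\lfloor N^sz\rfloor\big).
\]

\begin{theorem}\label{t:3}
The pressure $P$ is continuously differentiable, and for every $\ell>0$,
\[
B:=-P'(\ell)=\lim_{L\to\infty}B_L(\ell)\in(0,\infty).
\]
Under $\mu$, for every $f\in C_c^\infty(\R^3)$ with $\int f=0$, the variable $\int fh_N$ converges as $N\to\infty$, in law and with all moments, to a centered Gaussian with variance
\begin{equation}\label{e:var}
\|f\|_*^2:=\frac1{(2\pi)^3}\int_{\R^3}\frac{|\hat f(p,q)|^2}{|p|^{2s}+Bq^2}\,dp\,dq .
\end{equation}
\end{theorem}

For $s=1$ the limit is the three-dimensional Gaussian free field, up to a stretch of the vertical axis. For $s=2$ it is the Gaussian field of smectic elasticity, and we obtain the Landau--Peierls--Caill\'e law with its exact coefficient.

\begin{corollary}\label{c:4}
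Let $s=2$. As $(x,k)\to\infty$,
\[
\Var_\mu\big(h(x,k)-h(0,0)\big)=\frac{1+o(1)}{4\pi\sqrt{-P'(\ell)}}\,\log\big(|x|^2+|k|\big).
\]
\end{corollary}

We do not determine the value of $c_H$, nor the multiplicative constant in Theorem~\ref{t:2} for $s=1$.

\subsection{Proof overview}
\subsubsection{Local statistics}
The Helffer--Sj\"ostrand formula~\cite{HS} expresses a variance as the energy of a vector field on configuration space. In our model this energy has no vertical term. The walls enter only through a boundary condition: the vector field must be tangent to them. A Hardy inequality converts this condition into a vertical conductance at every site with a small gap. Log-concavity shows that such sites are never far away (Lemma~\ref{l:hole}), and the horizontal energy spreads their effect over the layer. This gives~\eqref{e:IR}. The idea of letting the fluctuations of an environment repair degenerate conductances appears, in other forms, in~\cite{MO,BR,Da}.

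\subsubsection{Global statistics}
As in~\cite{KV,NS,GOS}, the limiting stiffness is defined by a corrector problem. Two changes are needed. First, the label $k$ is not a tangent field, so we replace it by a smoothed label which depends only on the height. Second, with no maximum principle available, we control the vector field by truncating its $L^2$ norm over a whole box, which barely increases the energy. We then show that a linear statistic is close in $L^2$ to the divergence of an explicit tangent field. Integration by parts identifies its law.

\subsubsection*{Paper outline}
Section~\ref{s:2} collects consequences of log-concavity and bounds the free energy. Section~\ref{s:3} proves Theorem~\ref{t:1} and the asymptotics in Theorem~\ref{t:2}. Section~\ref{s:4} proves the remaining statements.

\section{Log-concavity preliminaries}\label{s:2}
Constants $c,C$ may depend on $\ell$, locally uniformly, except in statements about large $\ell$. We write $\|\cdot\|_r$ for the $L^r$ norm of a random variable. Functions of $h$ are taken invariant under adding a constant, and $\partial_y$ is the derivative in $h(y)$. Whenever $L\to\infty$, we allow the spacing in $\mu_L$ to be any $\ell_L\to\ell$.

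\subsection{Pr\'ekopa's theorem and consequences}
Write $h(x,k)=\psi_k(x)+c_k$ with $\sum_x\psi_k(x)=0$. Let $\bP$ be the law under which the $\psi_k$ are independent Gaussian surfaces. Their Fourier modes have variances $\omega(p)^{-s}$, where $\omega(p):=\sum_i4\sin^2(p_i/2)$. Integrating out the $c_k$ shows that the law of $(\psi_k)_k$ under $\mu_L$ is $\bP$ weighted by the log-concave function
\[
(L\ell-S)_+^{L-1},\qquad S:=\sum_k\max_x\big(\psi_k(x)-\psi_{k+1}(x)\big)\ge0 .
\]
Set $\sigma_L(\ell):=-L^{-3}\log\bE\,(L\ell-S)_+^{L-1}$. Then $L^{-3}\log Z_L+\sigma_L$ does not depend on $\ell$ and converges as $L\to\infty$. Hence $P_L=-\sigma_L'$, and $\sigma_L$ is convex by Pr\'ekopa's theorem~\cite{Pr}. The substitution $h=\ell h'$ gives
\begin{equation}\label{e:scale}
L^3\ell P_L=L^3-1-2\E H,\qquad L^3\ell^2B_L=L^3-1+2\E H-\Var(2H).
\end{equation}
In particular $0\le P_L\le1/\ell$, $\E H\le L^3/2$ and $B_L\le2/\ell^2$.

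We shall use three standard facts about $\mu_L$.
\begin{itemize}
\item[(F1)] If $\Phi$ is a $1$-Lipschitz function of $\nabla^sh$, then $\E e^{t(\Phi-\E\Phi)}\le e^{t^2/2}$ \cite{BE}.
\item[(F2)] A linear functional $X$ of $h$ is log-concave. So $|X-\E X|$ exceeds $t\sqrt{\Var X}$ with probability at most $Ce^{-ct}$.
\item[(F3)] The Poincar\'e constant of $\mu_L$ is at most $C\,\E\sum_yh(y)^2$ \cite{KLS}. By (F1) and $0\le g\le L\ell$, this is at most $L^C$.
\end{itemize}

\begin{lemma}\label{l:hole}
For all $t:\Lambda_L\to[0,\infty)$ we have $\mu_L(g\ge t)\le\exp\big(-P_L\sum_yt(y)\big)$.
\end{lemma}
\begin{proof}
By translation invariance all gaps have the same density at $0$. This density is $P_L$, because $Z_L(\ell-\epsilon)/Z_L(\ell)=\mu_L(g\ge\epsilon)$ and two given gaps are both below $\epsilon$ with probability $o(\epsilon)$. By Pr\'ekopa's theorem, $\epsilon\mapsto\log\mu_L(g\ge\epsilon t)$ is concave. It vanishes at $0$ and has derivative $-P_L\sum_yt(y)$ there.
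\end{proof}

\subsection{Tangent fields}\label{s:tan}
A family $u=(u(y))_y$ of $H^1$ functions on the polyhedron $\{g\ge0\}$ is called a \emph{tangent field} if, for every $y$, the function $\nabla_zu(y)$ has zero trace on the facet $\{g(y)=0\}$. Define
\begin{gather*}
Du(y):=\big((\partial_{y'}u(y))_{y'},\,\nabla^su(y)\big),\qquad \cE(u):=\sum_y\E|Du(y)|^2,\\
\partial^*u:=\sum_y\big(u(y)Ah(y)-\partial_yu(y)\big).
\end{gather*}

\begin{lemma}\label{l:HS}
{\rm(a)} Consider $\mu_L$, or its conditional law in a box given the exterior. Let $u$ be a tangent field, which in the second case vanishes outside the box. Then for smooth $Y$ growing at most polynomially with its derivatives,
\[
\E[Y\,\partial^*u]=\E(\partial Y,u),\qquad\E(\partial^*u)^2\le\cE(u).
\]
{\rm(b)} Under $\mu_L$, for each such $Y$ there is a tangent field $u^Y$ with
\[
\Var Y=\E(\partial Y,u^Y)=\cE(u^Y),\qquad\sum_y\|u^Y(y)\|_2^2\le L^C\Var Y .
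\]
If $Y$ is translation invariant, then $u^Y$ is stationary.
\end{lemma}
\begin{proof}
For smooth compactly supported tangent $u$, integration by parts gives the first identity and
\begin{equation}\label{e:Boch}
\E(\partial^*u)^2=\E\Big[\sum_{y,y'}\partial_{y'}u(y)\,\partial_yu(y')+(u,Au)\Big]\le\cE(u).
\end{equation}
There are no boundary terms: the facets are flat, so the derivative of $u$ in the direction $u$ is tangent as well.

In each column the constraint defines a fundamental domain of a reflection group. The group is generated by exchanges of consecutive heights and, in a box, by the reflections in the two fixed heights. A field is tangent exactly when its equivariant extension is locally in $H^1$. Radial mollification preserves equivariance, so smooth tangent fields are dense. On the torus, the unbounded directions are cut off with a function of the column sums. This proves (a).

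For (b), use (F3) to solve the Neumann problem $\partial^*\partial\Psi=Y-\E Y$. The even extension of $\Psi$ solves a divergence form equation with a locally Lipschitz coefficient, so it is locally in $H^2$. Hence $u^Y:=\partial\Psi$ is tangent. Its derivative is a symmetric matrix, so~\eqref{e:Boch} is an equality for it. The last bound is (F3), and stationarity follows from uniqueness of $\partial\Psi$.
\end{proof}

\subsection{Bounds on the free energy}
Let $m_\xi:=\frac2{\sqrt\pi}(\log\xi-\frac38\log\log\xi)$. We use the following case of~\cite[Theorem~1.2]{DRZ}. If a centered Gaussian field on a square of side comparable to $\xi$ has covariance $\pi^{-1}\log\frac{\xi}{1+|x-x'|}+O(1)$, then its maximum is tight around $m_\xi$. The distribution function of the maximum is log-concave, so its lower tail is then uniformly exponential.

\begin{lemma}\label{l:free}
Put $M^\pm:=m_\xi\pm C$ if $s=1$, and $M^+:=C\xi$, $M^-:=c\xi$ if $s=2$. For suitable $c,C$, all large integers $\xi$ and $L\ge L_0(\xi)$,
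\[
\bP(S\le LM^+)\ge e^{-CL^3/\xi^2},\qquad\bP(S\le LM^-)\le e^{-cL^3/\xi^2}.
\]
\end{lemma}
\begin{proof}
Let $\mathbf Q$ be obtained from $\bP$ by capping the variance of each Fourier mode at $\xi^{2s}$. Only modes with $|p|\le C/\xi$ change, and $d\mathbf Q/d\bP\le e^{CL^3/\xi^2}$. Under $\mathbf Q$, the event that $|\psi_k-\psi_{k+1}|\le M^+$ on a given square of side $\xi$ has probability at least $1/2$. For $s=1$ this is the result just quoted. For $s=2$ it follows from Dudley's bound, since the variances are at most $C\xi^2$ and those of the increments are at most $C\xi|x-x'|$. These events are symmetric and convex, so the Gaussian correlation inequality~\cite{Ro} gives the first bound.

For the second, let $\psi:=\psi_0-\psi_1$. Cauchy--Schwarz over the parity of $k$ gives $\bE e^{-tL^2S/2}\le(\bE e^{-tL^2\max\psi})^{L/2}$. By Markov's inequality it suffices to find $t>0$ such that
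\begin{equation}\label{e:lap}
\bE e^{-tL^2\max\psi}\le\exp\big(-tL^2M^--cL^2/\xi^2\big).
\end{equation}

Let $s=2$, and let $\Phi$ be the average over $x$ of $|\psi(x+\xi e_1)-2\psi(x)+\psi(x-\xi e_1)|$. The function $\max\psi-\psi$ is nonnegative and has average $\max\psi$, so $\Phi\le4\max\psi$. Also $\bE\Phi\ge c\xi$, and $\Phi$ is $(\xi^2/L)$-Lipschitz in $\nabla^2\psi$. Gaussian concentration gives~\eqref{e:lap} with $t$ a small multiple of $\xi^{-3}$.

Let $s=1$. Cut the two-dimensional torus along grid lines into rectangles $R$ with sides in $[\xi,2\xi]$. Write $\psi=\sum_R\psi^R+\phi$, where the $\psi^R$ are independent fields with zero boundary values and $\phi$ is the harmonic extension from the grid. Let $x_R$ maximize $\psi^R$ over a central square of side $\xi/2$. Denoting averages over $R$ by a bar,
\[
L^2\max\psi\ge\sum_R|R|\big(\psi^R(x_R)-\overline{\psi^R}\big)+\sum_R|R|\big(\phi(x_R)-\overline\phi\big).
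\]
By interior estimates for harmonic functions, $|\phi(x_R)-\overline\phi|^2$ is at most $C$ times the Dirichlet energy of $\psi$ in $R$. Hence, given the $\psi^R$, the last sum is a centered Gaussian with variance at most $C\xi^2L^2$. The terms of the first sum are independent, and each $\psi^R(x_R)-\overline{\psi^R}-m_\xi$ has a uniformly exponential lower tail. Taking $t$ a small multiple of $\xi^{-2}$, the left side of~\eqref{e:lap} is at most $\exp(-tL^2m_\xi+CL^2/\xi^2)$. This gives~\eqref{e:lap} once the constant in $M^-$ is large.
\end{proof}

We have $\bP(S\le L\ell-1)\le e^{-L^3\sigma_L}\le(L\ell)^{L}\,\bP(S\le L\ell)$. So for large $\ell$ and $L\ge L_0(\ell)$, the lemma and convexity give
\begin{equation}\label{e:order}
\sigma_L\asymp P_L\asymp\ell^{-3/4}e^{-\sqrt\pi\ell}\ \ (s=1),\qquad\sigma_L\asymp\ell P_L\asymp\ell^{-2}\ \ (s=2).
\end{equation}
As $P_L$ is non-increasing, for \emph{every} $\ell>0$ we have $P_L\ge c$ for all large $L$.

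\section{Local statistics}\label{s:3}
\subsection{Stiffness generated by the walls}
\begin{proposition}\label{p:coer}
Let $L$ be large, and let $(v(y))_{y\in\Lambda_L}$ be $H^1$ functions such that $v(y)$ has zero trace on $\{g(y)=0\}$. Then
\[
\sum_y\|v(y)\|_{3/2}^2\le C\sum_y\E|Dv(y)|^2+e^{-cL}\sum_y\|v(y)\|_2^2 .
\]
\end{proposition}
\begin{proof}
Let $b(y):=|Ah(y)|+|Ah(y+e_3)|$. Call $y$ \emph{good} if $g(y)\le1$ and $g(y)b(y)\le1$. Move $h(y)$ and $h(y+e_3)$ towards each other at equal speeds, and parametrize this line by the gap $t$. The two adjacent gaps only grow, so the line reaches the facet inside the polyhedron. Let $\rho(t)$ be the density of $\mu_L$ along it. Since $H$ is quadratic, $\rho(g)\le C\rho(t)$ for $t\in[0,g]$ whenever $y$ is good at gap $g$. In that case
\[
v^2\rho\,\big|_{t=g}\le C\int_0^{g}\Big(\frac{dv}{dt}\Big)^2\rho(t)\,dt .
\]
Integrating over $g\le1$ and over all such lines,
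\begin{equation}\label{e:Hardy}
\E\big[v(y)^2;\,y\text{ good}\big]\le C\,\E|Dv(y)|^2 .
\end{equation}

Let $Q_r(y)$ be the horizontal square of radius $r$ around $y$. Let $r(y)$ be the least $r\in[8,L/4]$ for which each of the four corner squares of side $\lfloor r/4\rfloor$ in $Q_r(y)$ contains a good site. Set $r(y)=\infty$ if there is none. A site with $g\le1/r$ and $b\le r$ is good. So by Lemma~\ref{l:hole} and (F1), for $8\le r\le L/4$,
\[
\mu_L(r(y)>r)\le4e^{-cr}+Cr^2e^{-cr^2}\le Ce^{-cr}.
\]

On $Q_r(y)$, the function $v$ is within $Cr^2\max|\nabla^sv|$ of a function which is constant ($s=1$) or affine ($s=2$). The latter is controlled by its values at the good sites in the corners. Hence, with $r=r(y)<\infty$,
\[
v(y)^2\le Cr^4\sum_{y'\in Q_r(y)}\big(|\nabla^sv(y')|^2+v(y')^21_{\{y'\text{ good}\}}\big).
\]
Divide by $r(y)^7$ and sum over $y$. Each $y'$ receives total weight at most $C\sum_{x\in\Z^2}(1+|x|)^{-3}<\infty$. With~\eqref{e:Hardy} this gives
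\[
\sum_y\E\big[v(y)^2r(y)^{-7}\big]\le C\sum_y\E|Dv(y)|^2 .
\]
The claim follows from H\"older's inequality, applied separately on $\{r(y)<\infty\}$, where $r(y)$ has bounded moments, and on $\{r(y)=\infty\}$, which has probability at most $e^{-cL}$.
\end{proof}

Applying this to $v=\nabla_zu^Y$ and using Lemma~\ref{l:HS}(b), we get
\begin{equation}\label{e:uY}
\sum_y\|\nabla_zu^Y(y)\|_{3/2}^2\le C\Var Y .
\end{equation}
Suppose that $\partial Y=(\nabla^s)^*f_1+\nabla_z^*f_2$ for some random fields $f_1,f_2$. Then $\Var Y=\E(f_1,\nabla^su^Y)+\E(f_2,\nabla_zu^Y)$, and H\"older's inequality gives
\begin{equation}\label{e:Poin}
\Var Y\le C\sum_y\big(\|f_1(y)\|_2^2+\|f_2(y)\|_3^2\big).
\end{equation}

\subsection{Proof of main results}
Throughout, we write $\eta:=(\nabla^sh,g)$.

\begin{proof}[Proof of Theorem~\ref{t:1}]
\emph{Step 1: variances.} For $Y=(f,h)$, optimizing~\eqref{e:Poin} over deterministic $f_1,f_2$ gives
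\[
\Var_{\mu_L}(f,h)\le CL^{-3}\sum_{(p,q)\ne0}\frac{|\hat f(p,q)|^2}{|p|^{2s}+q^2}.
\]
For fixed $f$ with zero sum, the terms with $q=0$ contribute $O(L^{-1}\log L)$, and the others form a convergent Riemann sum. So the increments are tight, and every limit point satisfies~\eqref{e:IR}. By~\eqref{e:IR}, each increment is an $L^2$ limit of finite linear combinations of $\eta$, which can be chosen the same for all limit points. The display also gives $\Var h(y)\le CL$, and hence by (F2),
\begin{equation}\label{e:max}
\mu_L\big(\max|h|\le L^{3/5}\big)\longrightarrow1 .
\end{equation}

\emph{Step 2: ergodicity.} Take a smooth local function of $\eta$ with bounded derivatives. By~\eqref{e:Poin}, its average over a horizontal square of side $r$ has variance at most $C/r^2$. So every limit point is ergodic, even under horizontal shifts alone.

\emph{Step 3: uniqueness.} Let $z_L:=L^{-3}\log Z_L$, which is bounded above. Given $L'\gg L$, we build a law $\nu$ on $\Lambda_{L'}$ out of $\mu_L$. Let
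\[
\delta:=L^{-1/10}+\frac2\ell\sup_{L''\ge L}|\ell_{L''}-\ell_L| .
\]
Choose a function $\theta$ on the cube of side $L$, with values in $[1/L,1-\delta]$ and slope at most $L^{-4/5}$. We take $\theta=1/L$ within distance $3$ of the boundary, and $\theta=1-\delta$ outside a boundary layer of width $CL^{4/5}$.

Pack $\Lambda_{L'}$ with such cubes. In each, independently, sample $h$ from $\mu_L$ conditioned on the event in~\eqref{e:max}, add a uniform constant in $[-1,1]$, and multiply by $\theta$. Give the leftover sites independent uniform values in $[-1/L,1/L]$. Let $\nu$ be the resulting law, modulo constants.

Inside a cube the new gaps are at least $\ell_{L'}-(1-\delta)\ell_L-2L^{-1/5}>0$. Near the cube boundaries all values are $O(L^{-2/5})$. So $\nu$ obeys the constraint. Moreover, $\nabla^s(\theta h)=\theta\nabla^sh+O(L^{-1/5})$, and the logarithm of the Jacobian is $\sum\log\theta=o(L^3)$. Thus both the energy and the entropy per site change by $o(1)$. Recall that $-\log Z_L$ is the mean energy of $\mu_L$ minus its entropy. The relative entropy therefore satisfies
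\[
0\le(L')^{-3}\,\mathrm{Ent}(\nu\,|\,\mu_{L'})\le z_{L'}-z_L+o(1),
\]
where $o(1)\to0$ as $L'\to\infty$ followed by $L\to\infty$. Hence $z_L$ converges, and the middle term is $o(1)$.

Let $Y$ be a bounded Lipschitz local function of $\nabla^sh$. By (F1) and the entropy inequality, the means of its spatial average under $\nu$ and $\mu_{L'}$ differ by $o(1)$. The mean under $\nu$ is $\E_{\mu_L}Y+o(1)$. So all limit points give the same law to $\nabla^sh$.

Finally, Lemma~\ref{l:hole} passes to the limit. It shows that almost surely $g(\cdot,k)$ grows sublinearly and has infimum zero. These two properties and $\nabla^sg$ determine $g$. So the law of $\eta$ is unique, and by Step~1 so is that of the increments.
\end{proof}

Step 3 also shows that $\sigma_L$ converges to a convex function $\sigma$. By its continuity, $\sigma(\ell)=-\lim L^{-3}\log\bP(S\le L\ell)$. We shall see in Section~\ref{s:4} that $P_L\to P=-\sigma'$. Given this, the case $s=1$ of Theorem~\ref{t:2} is~\eqref{e:order}. The case $s=2$ follows by convexity from the next proposition.

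\begin{proposition}\label{p:Helf}
If $s=2$, then $\ell^2\sigma(\ell)$ converges to some $c_H\in(0,\infty)$ as $\ell\to\infty$.
\end{proposition}
\begin{proof}
We claim that for large $\ell$ and all integers $\lambda\ge1$,
\begin{equation}\label{e:refine}
\sigma\big(\lambda(\ell+C\log\ell)\big)\le\lambda^{-2}\big(\sigma(\ell)+C\ell^{-4}\big).
\end{equation}
As $\sigma$ is monotone, letting $\lambda\to\infty$ and then $\ell\to\infty$ gives $\limsup\ell^2\sigma\le\liminf\ell^2\sigma$. The limit is positive and finite by~\eqref{e:order}.

Take a membrane on the torus of side $\lambda L$, divide it by $\lambda$, and view it as a field $\psi'$ on $\lambda^{-1}\Z^2$. Its modes have variances $\omega_\lambda^{-2}$, where $\omega_\lambda(p):=\lambda^2\omega(p/\lambda)\le|p|^2$. Fix an even Schwartz probability density $\kappa$ on $\R^2$ with $\hat\kappa$ supported in $\{|p|\le1\}$. Dilating $\kappa$ if needed, we may assume that $|\hat\kappa(p)|\le\omega(p)/|p|^2$ on this set. Then, in law,
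\[
\psi'=\sum_{x\in\Z^2}\kappa(\cdot-x)\psi(x)+R .
\]
Here $\psi$ is a membrane on the torus of side $L$, and $R$ is an independent Gaussian field whose modes have variances at most $C\min(|p|^{-2},|p|^{-4})$. By Poisson summation, the sum is a convex combination of the values of $\psi$.

Cap the variances of $R$ at $\ell^4$, and argue as in Lemma~\ref{l:free} with squares of side $\ell^2$. This shows that $\max|R|\le C\log\ell$ with probability at least $e^{-CL^2\ell^{-4}}$.

Now split the $\lambda L$ layers into $\lambda$ consecutive groups of $L$. In each group, require the coarse fields $\psi_k$ to satisfy $S\le L\ell$ and $\max|\psi_k|\le2L^{3/5}$. By~\eqref{e:max}, this has probability at least $e^{-L^3(\sigma(\ell)+o(1))}$ per group. The junctions between groups add only $o(L)$ to $S$. Require also that $\max|R|\le C\log\ell$ in every layer. Then the fine stack has $S\le\lambda L\cdot\lambda(\ell+C\log\ell)$. The total probability is at least $\exp(-\lambda L^3(\sigma(\ell)+C\ell^{-4}+o(1)))$, which gives~\eqref{e:refine}.
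\end{proof}

\section{Global statistics}\label{s:4}
\subsection{Corrector framework}
The field $\eta$ determines $h$ modulo the space $\mathcal K$ of constants ($s=1$), or of functions $a+b\cdot x$ ($s=2$). The derivatives $\partial_y$ act on functions of $\eta$. Under $\mu$, the conditional law of $h$ in a box is the one in Lemma~\ref{l:HS}(a).

We say that $v=v(\eta)\in L^2(\mu)$ has derivative $\partial_yv\in L^2(\mu)$ if
\begin{equation}\label{e:weak}
\E[Y\,\partial_yv]=\E\big[v\,(Y\,Ah(y)-\partial_yY)\big]
\end{equation}
for all smooth compactly supported local $Y$ which vanish near the facets involving $y$. A field $u$ is \emph{tangent} if, for $v=\nabla_zu(y)$, the corresponding identity for $\partial_{y+e_3}-\partial_y$ holds also when $Y$ does not vanish near $\{g(y)=0\}$. Given the exterior of any box, this is the notion of Subsection~\ref{s:tan}.

We identify a function $v$ with the stationary field of its translates. Let $\cW$ be the space of $v\in L^2(\mu)$ for which this field is tangent and $\|Dv\|^2:=\E|Dv(0)|^2<\infty$. By truncation, bounded functions are dense in $\cW$.

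Fix a smooth $\varrho\ge0$ supported in $[-1,1]$ with $\varrho(0)=1$. Define the \emph{smoothed label}
\[
T(x,k):=\frac{\sum_jj\,\varrho(\varphi(x,j)-\varphi(x,k))}{\sum_j\varrho(\varphi(x,j)-\varphi(x,k))}=:k+\zeta(x,k).
\]
It is tangent, since surfaces at equal heights get equal values. The field $\zeta$ is a stationary function of the gaps. By~\eqref{e:IR} and (F2),
\begin{equation}\label{e:crowd}
\mu\big(\varphi(x,k+m)-\varphi(x,k)\le3\big)\le Ce^{-c\sqrt m},
\end{equation}
so $\zeta$ and $|D\zeta|$ have all moments. Until it is identified in Proposition~\ref{p:mod}, $B$ will denote
\begin{equation}\label{e:B}
B:=\inf_{v\in\cW}\|D(\zeta+v)\|^2 .
\end{equation}
Let $\Xi$ be the $L^2$ limit of $D(\zeta+v)$ along a minimizing sequence, and let $\Xi_\parallel$ be its $\nabla^s$ component. Then
\begin{equation}\label{e:Xi}
\E[\Xi\cdot Dv]=0\ \ (v\in\cW),\qquad\E[\Xi\cdot D\zeta]=\E|\Xi|^2=B,\qquad\E\,\Xi_\parallel=0 .
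\end{equation}

Fix a cube $\cQ=(-a,a)^3$, and set
\[
Q_N:=\{(x,k):(x/N,k/N^s)\in\cQ\},\qquad\av{F}:=N^{-2-s}\sum_{y\in Q_N}F(y).
\]
Differences are summed only when all their sites lie in $Q_N$. Let $m:=\lceil N^{1/10}\rceil$. Let $G$ be the product, over $(x,k)$ within distance $2m$ of $Q_N$, of a smooth function of $\varphi(x,k+m)-\varphi(x,k)$ which rises from $0$ at $2$ to $1$ at $3$. On $\{G>0\}$ we have $|\zeta|\le m$ and $|D\zeta|\le Cm^2$ in $Q_N$. Also $|\partial G|\le N^C$, and $\mu(G<1)\le e^{-N^c}$ by~\eqref{e:crowd}.

For $\chi\in C_c^\infty(\cQ)$ we use two discretizations, both set to zero outside $Q_N$:
\[
\chi^\circ(x,k):=\chi(x/N,k/N^s),\qquad\chi^\sharp(x,k):=G\,\chi\big(x/N,T(x,k)/N^s\big).
\]
For large $N$, the field $\chi^\sharp$ is tangent and vanishes near the boundary of $Q_N$. We write $\chi_z$ for the derivative in the last coordinate.

\begin{lemma}\label{l:Leib}
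Suppose that $\av{u^2}\le K$ almost surely and $\E\av{|Du|^2}\le KN^{-2s}$. Then
\[
D(\chi^\sharp u)=G\chi^\circ Du+N^{-s}\chi_z^\circ\,u\,D\zeta+R+o(N^{-s})
\]
in the norm $(\E\av{|\cdot|^2})^{1/2}$. Here $R:=\nabla^s(\chi^\circ u)-\chi^\circ\nabla^su$ has only $\nabla^s$ components.
\end{lemma}
\begin{proof}
By interpolation, $\E\av{|\nabla u|^2}\le CN^{-2}$. On $\{G=1\}$ we have
\begin{gather*}
\chi^\sharp=\chi^\circ+N^{-s}\chi_z^\circ\zeta+O(m^2N^{-2s}),\qquad
\partial\chi^\sharp=N^{-s}\chi_z^\circ\,\partial\zeta+O(m^3N^{-2s}).
\end{gather*}
Further, $\nabla^s(\chi_z^\circ u\zeta)-\chi_z^\circ u\nabla^s\zeta$ has norm $O(m/N)$. The product rule gives the claim on this event, with error $O(m^3N^{-s-1})$. On $\{G<1\}$, the error terms containing $\partial u$ carry a factor $O(mN^{-s})$. All others have polynomially bounded fourth moments, and so are negligible.
\end{proof}

\subsection{Estimates on the energy of tangent fields}
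The next proposition is the main step. It says that a tangent field must pay for its vertical gradient at rate $B$.

\begin{proposition}\label{p:dual}
Let $\chi$ and $\Theta$ be smooth and compactly supported in $\cQ$, with $\Theta$ having as many components as $\nabla^sh$. Let $u=u_{N,L}$ be tangent fields under $\mu_L$ such that, for some $K$, all $N$ and all $L\ge L_0(N)$,
\begin{equation}\label{e:hyp}
\E\av{|Du|^2}\le KN^{-2s},\qquad\E\av{|\nabla_zu|^{3/2}}\le KN^{-3s/2}.
\end{equation}
Then, with $o(1)\to0$ as $L\to\infty$ followed by $N\to\infty$,
\[
N^s\,\E\av{\Theta^\circ\cdot\nabla^su+B\chi^\circ\nabla_zu}\le\Big(\int|\Theta|^2+B\chi^2\Big)^{1/2}\big(N^{2s}\E\av{|Du|^2}\big)^{1/2}+o(1).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: truncation.} Subtract from $u$ its orthogonal projection onto $\mathcal K$ in $\ell^2(Q_N)$. This preserves tangency, $\nabla^su$ and $\nabla_zu$, and does not increase $\av{|\partial u|^2}$. We then have
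\[
\av{|u|^3}^{1/3}\le CN^s\av{|\nabla^su|^{3/2}+|\nabla_zu|^{3/2}}^{2/3}.
\]
Indeed, the Poincar\'e inequality, first in $k$ and then in $x$, bounds the $L^{3/2}$ norm of $u$ by the right side. Interpolation does the same for $N\nabla u$. It remains to rescale $Q_N$ to $\cQ$ and use the embedding $W^{1,3/2}\subset L^3$. So $\E\av{|u|^3}^{1/2}\le C$ by~\eqref{e:hyp}.

Given $\epsilon>0$, take a smooth compactly supported $\theta:[0,\infty)\to[0,1]$ with $\theta=1$ on $[0,1/\epsilon]$ and $|t\theta'(t)|\le\epsilon$. Replace $u$ by $\theta(\av{u^2}^{1/2})\,u$. The factor does not depend on the site, so the new field is tangent, and $\av{|Du|^2}$ grows by a factor of at most $(1+\epsilon)^2$. The factor differs from $1$ with probability at most $C\epsilon^{3/2}$. By H\"older's inequality, the left side of the claim changes by at most $C\sqrt\epsilon$. Finally, $\av{|u|^{5/2}}\le\av{u^2}^{1/2}\av{|u|^3}^{1/2}$. We may therefore assume that
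\begin{equation}\label{e:bdd}
\av{u^2}\le C_\epsilon\ \text{ almost surely},\qquad\E\av{|u|^{5/2}}\le C_\epsilon .
\end{equation}

\emph{Step 2: infinite volume.} Fix $N$. Along a subsequence of $L$, the variables $u(y)$ and $\partial_{y'}u(y)$, tested against bounded continuous local functions, converge to elements of $L^2(\mu)$. The identities~\eqref{e:weak} pass to the limit, so the limit field is tangent. The left side of the claim converges, the energy is lower semicontinuous, and the convex bounds~\eqref{e:bdd} are preserved. So it suffices to treat tangent fields under $\mu$ which satisfy~\eqref{e:bdd} and the first bound in~\eqref{e:hyp}.

\emph{Step 3: testing against $\Xi$.} Translate each variable $(\chi^\sharp u)(y)$ back to the origin and sum over $y$. The result belongs to $\cW$. By stationarity and~\eqref{e:Xi}, $\E\av{\Xi\cdot D(\chi^\sharp u)}=0$. Lemma~\ref{l:Leib} turns this into
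\begin{equation}\label{e:test}
N^s\,\E\av{G\chi^\circ\,\Xi\cdot Du}=-\E\av{\chi_z^\circ u\ \Xi\cdot D\zeta}-\E\av{N^sR\cdot\Xi_\parallel}+o(1).
\end{equation}

Both terms on the right have the form $\E\av{b\,r}$, with $r$ stationary and $\E\av{|\nabla b|^2}=O(N^{-2})$. In the first, $r\in L^{5/3}$ and $\E\av{|b|^{5/2}}$ is bounded. In the second, $r\in L^2$ and $\E\av{|b|^2}$ is bounded. In either case we may approximate $r$ by a bounded function, and then replace it by its average over a fixed horizontal square, at a cost $o(1)$. By ergodicity under horizontal shifts, this average is close to $\E r$ when the square is large. Thus $\E\av{b\,r}=\E\av b\,\E r+o(1)$.

By~\eqref{e:Xi} and summation by parts, the right side of~\eqref{e:test} equals
\[
-B\,\E\av{\chi_z^\circ u}+o(1)=BN^s\,\E\av{\chi^\circ\nabla_zu}+o(1).
\]
So the left side of the claim is $N^s\E\av{(\Theta^\circ+G\chi^\circ\Xi)\cdot Du}+o(1)$. By~\eqref{e:Xi} again,
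\[
\E\av{|\Theta^\circ+G\chi^\circ\Xi|^2}\longrightarrow\int|\Theta|^2+B\chi^2 .
\]
Cauchy--Schwarz completes the proof, upon letting $\epsilon\to0$.
\end{proof}

\begin{proposition}\label{p:mod}
The constant in~\eqref{e:B} is positive, and $B_L(\ell_L)\to B$ whenever $\ell_L\to\ell$.
\end{proposition}
\begin{proof}
We write $\ell$ for $\ell_L$ on the torus. The field $U_0:=\varphi/\ell$ is tangent, and $\cE(U_0)=(L^3-1+2\E H)/\ell^2$. Put $Y:=2H/\ell$. For a periodic tangent field $w$ we have $\E\,\partial^*w=0$, and hence
\begin{equation}\label{e:cross}
\sum_y\E[DU_0(y)\cdot Dw(y)]=\frac2\ell\,\E(Ah,w)=\E[Y\,\partial^*w].
\end{equation}
By~\eqref{e:scale}, the field $U:=U_0-u^Y$ thus satisfies $\cE(U)=\cE(U_0)-\Var Y=L^3B_L$. Its differences are stationary, and $\E\nabla_zU=1$. Proposition~\ref{p:coer} with $v=\nabla_zU$ gives
\[
1\le\|\nabla_zU(0)\|_{3/2}^2\le CB_L+o(1).
\]
So $\liminf B_L>0$, and $N^{-s}U$ satisfies~\eqref{e:hyp}. Apply Proposition~\ref{p:dual} to it with $\Theta=0$, and let $\chi$ increase to $1_\cQ$. This gives $B\le\liminf B_L$.

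For the converse, pack $\Lambda_L$ with translates $Q$ of $Q_N$ at mutual distance $5$. The variables $Y-\E[Y\,|\,\text{exterior of }Q]$ are orthogonal components of $Y$. Each depends only on the field near its box. Let $V_N$ be the mean under $\mu$ of the conditional variance of $Y$ given the exterior of $Q_N$. Bessel's inequality and Fatou's lemma give
\begin{equation}\label{e:Bes}
\limsup_LB_L\le\|DU_0\|^2-\limsup_N\frac{V_N}{|Q_N|},\qquad\|DU_0\|^2=\frac{1+\E_\mu|\nabla^sh(0)|^2}{\ell^2}.
\end{equation}
By Lemma~\ref{l:HS}(a) and the conditional version of~\eqref{e:cross}, every tangent $w$ supported in $Q_N$ satisfies
\[
V_N\ge2\E[Y\partial^*w]-\E(\partial^*w)^2\ge\sum_y\E\big[2DU_0\cdot Dw-|Dw|^2\big](y).
\]
Take $w=\chi^\sharp(\tilde h/\ell-\zeta-v)$, where $v\in\cW$ is bounded and $\tilde h$ is $h$ minus its projection onto $\mathcal K$ in $\ell^2(Q_N)$. This field is tangent, because $\varphi/\ell$ and $T$ are. We have $\E\av{\tilde h^2}\le C\log N$ by~\eqref{e:IR}, and $|D\chi^\sharp|\le Cm^2/N$ on $\{G=1\}$. Also, the projection has rank at most $3$. Hence
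\[
Dw=\chi^\circ\big(DU_0-D(\zeta+v)\big)+o(1)
\]
in the norm of Lemma~\ref{l:Leib}. Letting $\chi$ increase to $1_\cQ$, we get $\liminf V_N/|Q_N|\ge\|DU_0\|^2-\|D(\zeta+v)\|^2$. With~\eqref{e:Bes} and~\eqref{e:B}, this gives $\limsup B_L\le B$.
\end{proof}

\subsection{Proof of main theorems}
\begin{proof}[Proof of Theorems~\ref{t:2} and~\ref{t:3}]
By Proposition~\ref{p:mod}, $B_L\to B$ locally uniformly in $\ell$, so $B$ is continuous. Since $P_L'=-B_L$ and $0\le P_L\le1/\ell$, it follows that $P_L$ converges locally uniformly to $P(\ell)=\int_\ell^\infty B$. Also $P=-\sigma'$. This completes the proof of Theorem~\ref{t:2} and gives the first part of Theorem~\ref{t:3}.

Fix $w\in C_c^\infty(\cQ)$ and set
\[
\cA:=(-\Delta)^s-B\,\partial_z^2,\qquad\mathcal I:=\int|\nabla^sw|^2+Bw_z^2=\|\cA w\|_*^2,
\]
where the derivatives are those of $\R^3$. Let
\[
f_N:=Aw^\circ+B\,\nabla_z^*\nabla_zw^\circ,\qquad F:=N^{(s-2)/2}(f_N,h).
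\]
Then $F$ is a centered function of $\eta$. By~\eqref{e:IR}, it differs from $\int(\cA w)h_N$ by $o(1)$ in $L^2(\mu)$.

\emph{Upper bound on the variance.} On the torus, let $u:=u^Y$ with $Y=(f_N,h)$, and let $V:=\Var_{\mu_L}F$. This is bounded, by~\eqref{e:Poin}. We have $N^{2s}\E\av{|Du|^2}\le V$, and~\eqref{e:hyp} holds by~\eqref{e:uY}. Summation by parts in $V=N^{s-2}\E(f_N,u)$ gives
\[
V=N^s\,\E\av{(\nabla^sw)^\circ\cdot\nabla^su+Bw_z^\circ\nabla_zu}+o(1).
\]
Proposition~\ref{p:dual} yields $V\le\sqrt{\mathcal IV}+o(1)$. Hence
\begin{equation}\label{e:up}
\limsup_N\Var_\mu F\le\mathcal I .
\end{equation}

\emph{Approximation by a divergence.} Given $\epsilon>0$, choose a bounded $v\in\cW$ with $\|D(\zeta+v)\|^2\le B+\epsilon$. Under $\mu$, define
\[
U:=w^\sharp+N^{-s}(w_z)^\sharp\,v,\qquad X:=N^{(s-2)/2}\,\partial^*U .
\]
The field $U$ is tangent and supported in $Q_N$. Apply Lemma~\ref{l:Leib} with $u\equiv1$ to its first term, and the product rule to its second. This gives
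\[
N^sDU=(\nabla^sw)^\circ+w_z^\circ\,D(\zeta+v)+o(1).
\]
Since $\nabla^s(\zeta+v)$ has mean zero, Lemma~\ref{l:HS}(a) gives $\limsup\E X^2\le\mathcal I+C\epsilon$.

On $\{G=1\}$ we have $|U-w^\circ|\le CmN^{-s}$, and $U$ is always bounded. So $N^{s-2}(f_N,U)\to\mathcal I$ in $L^1$. By Lemma~\ref{l:HS}(a), for $t\in\R$,
\[
\E[XF]=\mathcal I+o(1),\qquad\E[Xe^{itF}]=it\,\mathcal I\,\E e^{itF}+o(1).
\]
Together with~\eqref{e:up}, the first identity gives
\begin{equation}\label{e:close}
\limsup_N\E(F-X)^2\le C\epsilon .
\end{equation}
So the second holds with $F$ in place of $X$, as $\epsilon$ is arbitrary. The characteristic function $\phi$ of any limit point of $F$ therefore solves $\phi'(t)=-t\,\mathcal I\phi(t)$. Thus $F$ converges to a centered Gaussian with variance $\mathcal I$.

\emph{General test functions.} The functions $\cA w$ with $w\in C_c^\infty(\R^3)$ are dense for the norm $\|\cdot\|_*$. To see this, first approximate by an $f$ whose Fourier transform is smooth and compactly supported away from $0$. Then $\cA^{-1}f$ is a Schwartz function, which can be cut off. By~\eqref{e:IR}, $\limsup_N\Var\int fh_N\le C\|f\|_*^2$. This extends the convergence to all $f$ in the theorem. Moments converge by (F2).
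\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:4}]
Choose a Schwartz function $f$ whose Fourier transform is real, even and compactly supported away from $0$, with $\sum_{j\in\Z}\hat f(2^jp,4^jq)^2=1$. Let $F_j$ be the linear statistic of $h$ with Fourier multiplier $\hat f(2^jp,4^jq)$, and let $F_j^y$ be its translate by $y=(x,k)$. Put $J:=\log_4(|x|^2+|k|)$. By~\eqref{e:IR}, the scales $j>J$ contribute $O(1)$ in total. So, for a suitable constant $j_0$,
\[
\Var\big(h(y)-h(0)\big)=2\sum_{j_0\le j\le J}\big(\Var F_j-\Cov(F_j,F_j^y)\big)+O(1).
\]

For large $j$, the variable $F_j$ is arbitrarily close in $L^2$ to a variable $F$ from the previous proof, with $N=2^j$ and a suitable fixed $w$. By~\eqref{e:close}, it is also close to the corresponding $X$. Lemma~\ref{l:HS}(a) gives $\E[XF^y]=0$ as soon as the translate of $Q_N$ by $y$ is disjoint from $Q_N$. Hence $\Cov(F_j,F_j^y)\to0$ when both $j$ and $J-j$ tend to infinity. Finally,
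\[
\Var F_j\longrightarrow\|f\|_*^2=\frac1{(2\pi)^3}\int_{1\le|q|\le4}\int_{\R^2}\frac{dp\,dq}{|p|^4+Bq^2}=\frac{\log4}{8\pi\sqrt B},
\]
where the first equality uses the dilation invariance of the integrating measure. Multiplying by $2J$ gives the result.
\end{proof}

\end{document}
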